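\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Continuous symmetries of $C^\infty$-generic diffeomorphisms]
{A $C^\infty$-generic diffeomorphism does not embed in a flow and commutes with no circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smale's centralizer conjecture predicts that a generic diffeomorphism has no continuous symmetries. We study this prediction in the $C^\infty$ topology, on an arbitrary closed manifold and with no hyperbolicity assumption. We prove that a $C^\infty$-generic diffeomorphism is not the time-one map of a smooth flow, which is the smooth counterpart of a 1974 theorem of Palis, and that it commutes with no non-trivial smooth action of a compact connected Lie group. We also prove that every smooth vector field that it preserves vanishes on the wandering set and has a zero in each compact set invariant under both dynamics. No closing lemma is used. Instead, we use the symmetry itself to move the diffeomorphism onto a resonance, at which the symmetry can be destroyed.
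\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}

The twelfth problem in Smale's list \cite{Sm} asks whether, for each $r\ge1$, the typical $C^r$-diffeomorphism commutes only with its own iterates. Kopell \cite{Ko} answered it on the circle for $r\ge 2$. Bonatti, Crovisier and Wilkinson \cite{BCW} answered it on every closed manifold in the $C^1$ topology. In the $C^\infty$ topology and in higher dimension, the results in the literature require some form of hyperbolicity. Palis and Yoccoz \cite{PY1,PY2} treated Axiom A diffeomorphisms with strong transversality and Anosov diffeomorphisms of tori. Fisher \cite{Fi} considered Axiom A diffeomorphisms without cycles, and Burslem \cite{Bu} certain partially hyperbolic ones. Rocha and Varandas \cite{RV} proved that the centralizer of a $C^r$-generic diffeomorphism is trivial on its hyperbolic basic sets, for every $1\le r\le\infty$. We refer to \cite{LOS} for the analogous problem for vector fields.

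The simplest way for a diffeomorphism to have a large centralizer is to belong to a flow. Palis \cite{Pa} proved that this does not happen for a $C^1$-generic diffeomorphism (see also the account in \cite{BCVW}). His result is sometimes quoted for all $C^r$ topologies, but the arguments we know detect the obstruction at periodic orbits, and these are supplied by Pugh's $C^1$ closing lemma \cite{Pu}. In the $C^\infty$ topology one has to allow for open sets of diffeomorphisms with no periodic points at all.

The difficulty is not only technical. By KAM theory, a volume preserving diffeomorphism of a torus that is $C^\infty$-close to a Diophantine translation, and has the same mean rotation vector, is smoothly conjugate to that translation. This is the phenomenon behind Herman's counterexample to the Hamiltonian closing lemma \cite{He}. All these diffeomorphisms embed in flows and commute with circle actions. A general proof must therefore find a substitute for changing the rotation vector, on a manifold where no rotation vector may be defined.

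Our purpose is to provide such a substitute. We use it to prove Palis's theorem in the $C^\infty$ topology and to exclude all compact connected groups of symmetries, on every closed manifold (Theorem~\ref{thm:A}). We also obtain strong restrictions on arbitrary commuting flows (Theorem~\ref{thm:B}). We do not prove Smale's conjecture itself: discrete symmetries, and one type of commuting flow, remain out of reach. They are discussed in the questions at the end of the article.

\subsection*{Preliminaries}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge1$, and smooth means $C^\infty$. The group $\Diff^\infty(M)$ carries the $C^\infty$ topology, in which it is a Baire space. Given $f\in\Diff^\infty(M)$, the \emph{Lie algebra of the centralizer} of $f$ is
$$
\fz(f)=\{X \text{ smooth vector field on } M\colon f_*X=X\}.
$$
Thus $X\in\fz(f)$ if and only if the flow $(\varphi_s)_{s\in\R}$ of $X$ commutes with $f$. In this case the open set $\{X\ne0\}$ is invariant under $f$ and under the flow.

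A point is \emph{wandering} if it has a neighborhood $B$ with $f^n(B)\cap B=\emptyset$ for all $n\neq0$. The set of non-wandering points is denoted by $\Omega(f)$. By the Kupka--Smale theorem, all periodic points of a $C^\infty$-generic diffeomorphism are hyperbolic.

For a diffeomorphism $g$ and a covector $\zeta\in T_y^*M$ we write
$$
g\cdot\zeta=\zeta\circ Dg(y)^{-1}\in T^*_{g(y)}M.
$$
We fix $m=6\cdot d!$ and an integer $\sigma>m+d/2$, and we let $\cH$ be the real Hilbert space of vector fields of Sobolev class $H^\sigma$. It embeds compactly in the space of $C^m$ vector fields. For a smooth flow $(\varphi_s)$, the operators $(\varphi_s)_*$ with $|s|\le1$ are uniformly bounded on $\cH$.

\subsection*{Statement of the main results}

Our first result says that a generic diffeomorphism and a flow commuting with it satisfy no relation, not even locally.

\begin{maintheorem}\label{thm:A}
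There is a residual subset $\cR\subset\Diff^\infty(M)$ with the following property. Let $f\in\cR$, let $X\in\fz(f)$ and let $(\varphi_s)$ be the flow of $X$. Then, for every $(q,p)\in\Z\times\R$ other than $(0,0)$, the field $X$ vanishes on the interior of the set of fixed points of $f^q\circ\varphi_p$. In particular, if $X\not\equiv0$ then the action $(n,s)\mapsto f^n\circ\varphi_s$ of $\Z\times\R$ is faithful.
\end{maintheorem}

The relation $f=\varphi_1$ is the subject of Palis's theorem.

\begin{maincorollary}\label{cor:flow}
On every closed manifold, a $C^\infty$-generic diffeomorphism is not the time-one map of a smooth flow.
\end{maincorollary}

The relation $\varphi_p=\id$ corresponds to circle actions.

\begin{maincorollary}\label{cor:compact}
On every closed manifold, a $C^\infty$-generic diffeomorphism commutes with no non-trivial smooth action of a compact connected Lie group.
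\end{maincorollary}

Our second result concerns the zeros of an arbitrary element of $\fz(f)$.

\begin{maintheorem}\label{thm:B}
The set $\cR$ can be chosen so that, for every $f\in\cR$ and every $X\in\fz(f)$:
\begin{enumerate}
\item $X$ vanishes at every wandering point of $f$;
\item $X$ has a zero in every non-empty compact set that is invariant under $f$ and under the flow of $X$.
\end{enumerate}
In particular, $f$ preserves no nowhere vanishing smooth vector field.
\end{maintheorem}

In item (1) nothing is assumed about the limit sets of the wandering orbits. They need not be hyperbolic, or contain periodic points. This gives the following consequence.

\begin{maincorollary}\label{cor:Lie}
Let $f\in\cR$. Assume that $\Omega(f)$ has empty interior or, more generally, that the periodic points are dense in its interior. Then $\fz(f)=\{0\}$, and every smooth path in the centralizer of $f$ is constant.
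\end{maincorollary}

Let us outline the proofs. In Section~\ref{sec:wandering} we reduce everything to destroying one given symmetry $X$, together with all vector fields near it, and we do so when $X$ is non-zero at a wandering point. The recurrent case is the core of the paper. The diffeomorphisms $f\circ\varphi_t$ still commute with $X$, and an arbitrarily small $t$ suffices to make resonant a mode that oscillates quickly along $X$. In Section~\ref{sec:criterion} we find such a mode by Plancherel's theorem on $\Z\times\R$, and we show that a second perturbation then destroys $X$. This requires almost invariant covectors along an orbit, which are constructed in Section~\ref{sec:covectors}.

Several ingredients have classical origins. The use of a compact family of less regular symmetries to pass from density to genericity is taken from \cite{BCW}. Comparing the symmetries that extend to the future with those that extend to the past is the method of \cite{Ko,PY1}. That resonances obstruct symmetries goes back to Poincar\'e's proof of non-integrability \cite{Po}. The duality between bounded vectors and covectors in Lemma~\ref{le:duality} is in the spirit of Ma\~n\'e's characterization of hyperbolicity \cite{Ma}.

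\section{Fragile symmetries and the wandering set}\label{sec:wandering}

We say that $X\in\fz(f)$ is \emph{fragile} if there is $\eta>0$ such that every neighborhood of $f$ in $\Diff^\infty(M)$ contains a diffeomorphism $g$ which preserves no $V\in\cH$ with $\|V-X\|_\cH\le\eta$. The constant $\eta$ may depend on $f$ and $X$ in any way.

\begin{lemma}\label{le:meager}
The set of $f\in\Diff^\infty(M)$ such that $\fz(f)$ contains a fragile field is meager.
\end{lemma}

\begin{proof}
For a closed ball $\mathcal K\subset\cH$, let $F(\mathcal K)$ be the set of diffeomorphisms that preserve some element of $\mathcal K$. This set is closed. Indeed, if $f_n\to f$ and $f_n$ preserves $V_n\in\mathcal K$, then a subsequence of $(V_n)$ converges weakly, and hence uniformly, to some $V\in\mathcal K$. The identity $Df_n\,V_n=V_n\circ f_n$ passes to the limit.

Consider the countably many balls with rational radius and center in a fixed countable dense subset of $\cH$. If $X\in\fz(f)$ is fragile with constant $\eta$, one of these balls $\mathcal K$ contains $X$ and lies within distance $\eta$ of $X$. Then $f$ belongs to the boundary of the closed set $F(\mathcal K)$, which is nowhere dense.
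\end{proof}

From now on, $\cR$ is the set of diffeomorphisms $f$ whose periodic points are all hyperbolic and such that $\fz(f)$ contains no fragile field. It is residual. Theorem~\ref{thm:B}(1) is a consequence of the following proposition.

\begin{proposition}\label{pr:wandering}
If $X\in\fz(f)$ is non-zero at a wandering point of $f$, then $X$ is fragile.
\end{proposition}

Choose a small open coordinate ball $B$, disjoint from all its iterates, such that $X\neq0$ on $\overline B$. Let $\fs^+$ and $\fs^-$ be the vector spaces of $C^m$ vector fields $V$ on $B$ such that
$$
\sup_{n\ge0}\|(f^{n})_*V\|_{C^2(f^n(B))}<\infty
\quad\text{and}\quad
\sup_{n\ge0}\|(f^{-n})_*V\|_{C^2(f^{-n}(B))}<\infty,
$$
respectively. Denote by $J^k_x\fs^\pm$ the space of $k$-jets at $x$ of elements of $\fs^\pm$. We first show that these spaces are small.

\begin{lemma}\label{le:jets}
There is $x\in B$ such that $J^m_x\fs^+$ and $J^m_x\fs^-$ both have dimension at most $2d(m+1)^{d-1}$.
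\end{lemma}

\begin{proof}
The functions $y\mapsto\dim J^2_y\fs^\pm$ are lower semicontinuous, bounded and integer valued. Hence they are locally constant on an open and dense subset of $B$. Since the iterates of $B$ are disjoint, $\sum_{n\in\Z}|\det Df^n(y)|<\infty$ for almost every $y\in B$. Choose $x$ with both properties. We treat $\fs^+$, the case of $\fs^-$ being symmetric.

The smallest singular value $\tau_n$ of $Df^n(x)$ tends to $0$ as $n\to+\infty$. Take unit vectors $e_n$ with $|Df^n(x)e_n|=\tau_n$, and let $e$ be an accumulation point of $(e_n)$. Suppose that $V\in\fs^+$ has vanishing $1$-jet at $x$, and let $Q=D^2V(x)$. The second derivative of a vector field at such a point is a tensor. So the second derivative of $(f^n)_*V$ at $f^n(x)$, evaluated twice on $Df^n(x)e_n$, equals $Df^n(x)\,Q(e_n,e_n)$. Therefore $\tau_n|Q(e_n,e_n)|\le C\tau_n^2$ with $C$ independent of $n$, and $Q(e,e)=0$. Writing $2$-jets as triples, we have shown that
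\begin{equation}\label{eq:symbol}
(0,0,Q)\in J^2_x\fs^+\quad\Longrightarrow\quad Q(e,e)=0.
\end{equation}

Now let $V\in\fs^+$ have vanishing $(k-1)$-jet at $x$, where $2\le k\le m$, and let $P$ be the homogeneous term of degree $k$ in its Taylor expansion. For $z\in\R^d$, the $2$-jet of $\rho^{2-k}V$ at $x+\rho z$ converges to $(0,0,D^2P(z))$ as $\rho\to0$. The subspaces $J^2_y\fs^+$ have constant dimension near $x$, so they are spanned by the $2$-jets of finitely many fixed fields and vary continuously with $y$. Hence $(0,0,D^2P(z))\in J^2_x\fs^+$, and \eqref{eq:symbol} gives $\partial_e^2P\equiv0$.

Thus, in linear coordinates with first basis vector $e$, the lowest order term of each non-zero element of $J^m_x\fs^+$ has degree at most one in the first variable. The polynomial vector fields of degree at most $m$ with this property form a space of dimension at most $2d(m+1)^{d-1}$. Filtering $J^m_x\fs^+$ by the order of vanishing, we obtain the lemma.
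\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:wandering}]
Let $x$ be given by Lemma~\ref{le:jets}. Choose $\eta>0$ so that $V(x)\ne0$ whenever $\|V-X\|_\cH\le\eta$. Let $G$ be the group of $(m+1)$-jets at $x$ of diffeomorphisms fixing $x$. It acts on $m$-jets of vector fields, and the set
$$
\Sigma=\{(h,u,v)\in G\times J^m_x\fs^-\times J^m_x\fs^+\colon u(x)\ne0,\ h_*u=v\}
$$
is semialgebraic.

Fix $u$ and $v$, and take linear coordinates centered at $x$ with $u(x)=\partial_1$. Let $h_k$ be the homogeneous part of degree $k\le m+1$ of $h$. The terms of degree $k-1$ in the equation $Dh\,u=v\circ h$ express $\partial_1h_k$ in terms of $h_1,\dots,h_{k-1}$. So $h$ is determined by its restriction to the hyperplane $\{y_1=0\}$, and the fiber of $\Sigma$ over $(u,v)$ has dimension at most $d(m+2)^{d-1}$. Since $m=6\cdot d!$, we get
$$
\dim\Sigma\le5d(m+2)^{d-1}<d\Big(\frac{(m+2)^d}{d!}-1\Big)\le\dim G .
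$$
The projection of $\Sigma$ to $G$ is therefore a semialgebraic set of positive codimension, and so it is nowhere dense. Using a fixed bump function, we find diffeomorphisms $h$, supported in $B$, fixing $x$ and arbitrarily $C^\infty$-close to the identity, whose $(m+1)$-jets at $x$ lie outside this projection.

Put $g=f\circ h$. On $B$ we have $g^{-n}=f^{-n}$ and $g^n=f^n\circ h$ for all $n\ge1$. If $g$ preserves $V\in\cH$, then $V|_B\in\fs^-$ and $h_*(V|_B)\in\fs^+$, because $V$ has finite $C^2$ norm on $M$. By the choice of $h$ this forces $V(x)=0$, so $\|V-X\|_\cH>\eta$.
\end{proof}

\section{A resonance criterion for fragility}\label{sec:criterion}

Fix $f$ and $X\in\fz(f)$, with flow $(\varphi_s)$. Given $x\in M$, let $\gamma(n,s)=f^n(\varphi_s(x))$. A \emph{test covector} is a smooth compactly supported map $\xi\colon\Z\times\R\to T^*M$ with $\xi(n,s)\in T^*_{\gamma(n,s)}M$, for some choice of $x$. Its failure to be invariant is measured by
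$$
\delta_0\xi(n,s)=f^{-1}\cdot\xi(n+1,s)-\xi(n,s),
\qquad
\delta_1\xi(n,s)=\frac{d}{du}\Big|_{u=0}\varphi_{-u}\cdot\xi(n,s+u).
$$
Integrals over $\Z\times\R$ refer to the product of counting measure and Lebesgue measure. For $K\subset M$ we set
$$
\|\xi\|_K^2=\int_{\gamma^{-1}(K)}|\xi|^2,
\qquad
\|\delta\xi\|^2=\int\big(|\delta_0\xi|^2+|\delta_1\xi|^2\big).
$$

\begin{proposition}\label{pr:criterion}
Let $K$ be a compact set on which $X$ has no zeros. Assume that for every $\kappa>0$ there is a test covector with $\|\delta\xi\|<\kappa\|\xi\|_K$. Then $X$ is fragile.
\end{proposition}

The hypothesis says nothing about the size of $\xi$ outside $K$, which may be enormous compared with $\|\xi\|_K$. For this reason a single bump function will not do, and we use a nested sequence of them.

\subsection{The perturbations}

Every point of $K$ is the center of a chart with image $\{|y|<3\}\subset\R^d$ in which $X=a\,\partial_1$ for a constant $a>0$. Finitely many of the corresponding unit balls cover $K$, and one of them satisfies the hypothesis of the proposition for all $\kappa$. So we may assume that $K=\{|y|\le1\}$ in such a chart. A change of Riemannian metric only affects constants, so we may also assume that the metric is Euclidean on $\{|y|\le2\}$. Below, $C$ denotes constants that depend only on $f$, $X$, the chart and the chosen norms.

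For $j\ge1$ let $B_j=\{|y|\le2-2^{1-j}\}$, so that $B_1=K$. Choose smooth functions $\beta_j\colon M\to[0,1]$, equal to $1$ on $B_j$ and supported in $B_{j+1}$, with $\|\beta_j\|_{C^r}\le C_r2^{jr}$ for every $r$. Given $N\ge1$, put
$$
a_j=e^{-j^2},\qquad N_j=Ne^{4j},\qquad w=\sum_{j\ge1}2^{-j}a_j^2\beta_j^2 .
$$
The weight $w$ is bounded, does not depend on $N$, and is at least $a_1^2/2$ on $K$. Let $(Z_\nu)$ be the countable family of vector fields
$$
\frac{a_j}{N_j}\,\beta_j\cos(N_jy_1)\,\partial_k,
\qquad
\frac{a_j}{N_j}\,\beta_j\sin(N_jy_1)\,\partial_k
\qquad(j\ge1,\ 1\le k\le d).
$$
We write $\sum'_\nu$ for a sum over this family in which the fields with index $j$ have weight $2^{-j}$. The total weight is $2d$. We have $\|Z_\nu\|_{C^r}\le C_r'\,a_jN_j^{r-1}$, so for fixed $N$ the family is bounded in every $C^r$ norm.

Let $(h^\nu_u)$ be the flow of $Z_\nu$. For $0<\vep\le N^{-2}$ define linear operators on vector fields by
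$$
L_\nu V=\frac{(h^\nu_\vep)^*V-V}{\vep},
\qquad
R_\nu V=L_\nu V-[Z_\nu,V].
$$
For an operator $L$ of this kind, $|L|(y)$ denotes the norm of the linear map $\cH\ni V\mapsto(LV)(y)$.

\begin{lemma}\label{le:packets}
There is $b>0$, independent of $N$ and $\vep$, such that at every point $y\in M$ and for every $\zeta\in T_y^*M$:
\begin{enumerate}
\item $\sum'_\nu|\zeta([X,Z_\nu])|^2\ge a^2w\,|\zeta|^2$;
\item $\sum'_\nu|Z_\nu|^2\le CN^{-2}w$;
\item $\sum'_\nu|R_\nu|^2\le CN^4\vep^2w$;
\item $\sum'_\nu|L_\nu|^2\le b^2w$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the chart, $[X,Z_\nu]=a\,\partial_1Z_\nu$. The two fields with indices $j,k$ contribute
$$
a^2a_j^2\big(\beta_j^2+N_j^{-2}(\partial_1\beta_j)^2\big)\,\zeta(\partial_k)^2
$$
to the sum in (1), before weighting. This proves (1), and (2) is immediate.

By Taylor's formula,
$$
R_\nu V=\frac1\vep\int_0^\vep(\vep-u)\,(h^\nu_u)^*[Z_\nu,[Z_\nu,V]]\,du .
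$$
This field vanishes outside $B_{j+1}$, and $\beta_{j+1}=1$ on $B_{j+1}$. Moreover $\|Z_\nu\|_{C^1}\le C$ and $\|Z_\nu\|_{C^2}^2\le Ca_j^2N_j^2\le CN^2a_{j+1}$. Hence $|R_\nu|\le CN^2\vep\,a_{j+1}\beta_{j+1}$. Since $\sum_j2^{-j}a_{j+1}^2\beta_{j+1}^2\le2w$, we obtain (3).

Finally, $a_j2^j/N_j\le Ca_{j+1}$, so that
$$
|Z_\nu|+|DZ_\nu|\le C\big(a_j\beta_j+a_{j+1}\beta_{j+1}\big).
$$
Together with (3) and $\vep\le N^{-2}$, this gives (4).
\end{proof}

\subsection{Fourier analysis along an orbit}

Let $\xi$ be a test covector. For a continuous vector field $V$, let $\langle\xi,V\rangle$ be the function $(n,s)\mapsto\xi(n,s)\big(V(\gamma(n,s))\big)$. For $(\theta,\lambda)\in[-\pi,\pi]\times\R$ define
$$
D(V)=D_{\theta,\lambda}(V)=\sum_{n\in\Z}\int_\R e^{-i(n\theta+\lambda s)}\langle\xi,V\rangle(n,s)\,ds .
$$
Define $D^0$ and $D^1$ in the same way, with $\delta_0\xi$ and $\delta_1\xi$ in place of $\xi$. For $V$ of class $C^1$ we have
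\begin{align*}
\langle\xi,f_*V\rangle(n+1,s)&=\langle\xi,V\rangle(n,s)+\langle\delta_0\xi,V\rangle(n,s),\\
\partial_s\langle\xi,V\rangle&=\langle\xi,[X,V]\rangle+\langle\delta_1\xi,V\rangle,
\end{align*}
and therefore
\begin{equation}\label{eq:intertwine}
D(f_*V)=e^{-i\theta}\big(D(V)+D^0(V)\big),
\qquad
D([X,V])=i\lambda D(V)-D^1(V).
\end{equation}

Fix an orthonormal basis $(e_l)$ of $\cH$. For a bounded real-linear functional $A\colon\cH\to\mathbb C$ put $\|A\|^2=\sum_l|A(e_l)|^2$, so that $|A(V)|\le\|A\|\,\|V\|_\cH$. Let $d\mu=d\theta\,d\lambda/4\pi^2$. For every bounded operator $L$ from $\cH$ to the continuous vector fields, Plancherel's theorem gives
\begin{equation}\label{eq:HS}
\int\|D\circ L\|^2\,d\mu=\int\sum_l\langle\xi,Le_l\rangle^2\le\int\big(|L|\circ\gamma\big)^2\,|\xi|^2 .
\end{equation}
In the same way,
\begin{equation}\label{eq:defect}
\int\big(\|D^0\|^2+\|D^1\|^2\big)\,d\mu\le C\|\delta\xi\|^2 .
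\end{equation}

The next lemma says that $D$ is almost invariant under a suitable small perturbation of $f$.

\begin{lemma}\label{le:resonance}
Assume that $|\lambda|\ge\pi$ and let $t=-\theta/\lambda$. Then, for every $U\in\cH$,
$$
\big|D\big((f\circ\varphi_t)_*U-U\big)\big|\le C\big(\|D^0\|+\|D^1\|\big)\|U\|_\cH .
$$
\end{lemma}

\begin{proof}
Put $U_u=(\varphi_u)_*U$. As $\partial_uU_u=-[X,U_u]$, the second identity in \eqref{eq:intertwine} gives $\frac{d}{du}D(U_u)=-i\lambda D(U_u)+D^1(U_u)$. Integrating, and then using the first identity, we get
$$
D(f_*U_t)=e^{-i(\theta+\lambda t)}\Big(D(U)+\int_0^te^{i\lambda u}D^1(U_u)\,du\Big)+e^{-i\theta}D^0(U_t).
$$
Here $\theta+\lambda t=0$ and $|t|\le1$, and $\|U_u\|_\cH\le C\|U\|_\cH$ for $|u|\le1$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:criterion}}

We show that $X$ is fragile with constant $\eta=a/(4b)$. Let $\mathcal U$ be a neighborhood of $f$. The parameters $\lambda_0,N,\vep,\kappa$ will be chosen in this order.

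Take $\lambda_0\ge\pi$ so large that $f\circ\varphi_t$ lies in the interior of $\mathcal U$ for all $|t|\le\pi/\lambda_0$. Once $N$ is fixed, the family $(Z_\nu)$ is bounded in every $C^r$ norm. So for all sufficiently small $\vep$,
\begin{equation}\label{eq:inU}
h^\nu_\vep\circ f\circ\varphi_t\in\mathcal U\qquad\text{for every $\nu$ and every $|t|\le\pi/\lambda_0$.}
\end{equation}
Let $\xi$ be a test covector with $\|\delta\xi\|<\kappa\|\xi\|_K$, normalized by $\int(w\circ\gamma)|\xi|^2=1$. As $w\ge a_1^2/2$ on $K$, we have $\|\delta\xi\|\le C\kappa$.

We first bound the response of $X$ to the perturbations from below. By Plancherel's theorem and Lemma~\ref{le:packets}(1),
$$
{\sum_\nu}'\int|D([X,Z_\nu])|^2\,d\mu\ge a^2 .
$$
Low frequencies contribute little to this sum. Indeed, by \eqref{eq:intertwine} and Lemma~\ref{le:packets}(2),
$$
{\sum_\nu}'\int_{|\lambda|<\lambda_0}|D([X,Z_\nu])|^2\,d\mu\le C\big(\lambda_0^2N^{-2}+\kappa^2\big).
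$$
Also $L_\nu X=-[X,Z_\nu]+R_\nu X$, and Lemma~\ref{le:packets}(3) gives
$$
{\sum_\nu}'\int|D(R_\nu X)|^2\,d\mu\le CN^4\vep^2 .
$$
Choose $N$ large, and then $\vep$ small and satisfying \eqref{eq:inU}. By the triangle inequality in $L^2$, for every small enough $\kappa$ we get
\begin{equation}\label{eq:lower}
{\sum_\nu}'\int_{|\lambda|\ge\lambda_0}|D(L_\nu X)|^2\,d\mu\ge\frac{a^2}4 .
\end{equation}

Next, let $C_1$ be the constant in Lemma~\ref{le:resonance}, and define
$$
E_\nu(\theta,\lambda)=\eta\Big(\|D\circ L_\nu\|+\frac{C_1}{\vep}\big(\|D^0\|+\|D^1\|\big)\Big).
$$
By \eqref{eq:HS}, \eqref{eq:defect} and Lemma~\ref{le:packets}(4),
\begin{equation}\label{eq:upper}
{\sum_\nu}'\int E_\nu^2\,d\mu\le3\eta^2\Big(b^2+\frac{C\kappa^2}{\vep^2}\Big)=\frac{3a^2}{16}+\frac{3C\eta^2\kappa^2}{\vep^2}.
\end{equation}
Choose $\kappa$ so small that this is less than $a^2/4$. Comparing \eqref{eq:lower} and \eqref{eq:upper}, we find $\nu$ and $(\theta,\lambda)$ with $|\lambda|\ge\lambda_0$ such that
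\begin{equation}\label{eq:good}
|D_{\theta,\lambda}(L_\nu X)|>E_\nu(\theta,\lambda).
\end{equation}

Put $t=-\theta/\lambda$ and $g=h^\nu_\vep\circ f\circ\varphi_t$. By \eqref{eq:inU}, $g\in\mathcal U$. Suppose that $g$ preserves $V=X+U$ with $\|U\|_\cH\le\eta$. Then $(f\circ\varphi_t)_*V=(h^\nu_\vep)^*V$. Since $f\circ\varphi_t$ preserves $X$, this can be written as
$$
(f\circ\varphi_t)_*U-U=\vep L_\nu X+\vep L_\nu U .
$$
Applying $D_{\theta,\lambda}$ and Lemma~\ref{le:resonance}, we obtain $|D_{\theta,\lambda}(L_\nu X)|\le E_\nu(\theta,\lambda)$, which contradicts \eqref{eq:good}. Hence $X$ is fragile. \qed

\section{Almost invariant covectors and proofs of the main results}\label{sec:covectors}

The field $X$ is an invariant vector, while Proposition~\ref{pr:criterion} asks for almost invariant covectors. We pass from one to the other in two situations.

\subsection{Proof of Theorem~\ref{thm:A}}

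The following lemma needs only recurrence. It uses no invariant measure, and no control of the derivative between returns.

\begin{lemma}\label{le:duality}
Let $X\in\fz(f)$ and let $K_0$ be a compact set on which $X$ has no zeros. Let $x_j=f^j(x)$ be an orbit such that $I=\{j\ge0\colon x_j\in K_0\}$ is infinite. Then for every $\kappa>0$ there is a finitely supported sequence $\zeta_j\in T^*_{x_j}M$, $j\in\Z$, such that
$$
\sum_{j\in\Z}|f^{-1}\cdot\zeta_{j+1}-\zeta_j|^2<\kappa^2\sum_{j\in I}|\zeta_j|^2 .
$$
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $\kappa$. Write $(\Delta\zeta)_j=f^{-1}\cdot\zeta_{j+1}-\zeta_j$, and use $\ell^2$ norms for sequences. Let $u_j\in T_{x_j}M$ be a sequence with finite support contained in $I$. Then the functional $\Delta\zeta\mapsto\sum_j\zeta_j(u_j)$ is well defined and has norm at most $\|u\|/\kappa$. By the Riesz representation theorem in the closure of the range of $\Delta$, there is a sequence $v_j\in T_{x_j}M$, depending linearly on $u$, with $\sum_j(\Delta\zeta)_j(v_j)=\sum_j\zeta_j(u_j)$ for all $\zeta$. Thus
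\begin{equation}\label{eq:solve}
Df\,v_{j-1}-v_j=u_j\quad\text{for all } j,\qquad\|v\|\le\|u\|/\kappa .
\end{equation}

Fix a large integer $L$ and take $d+1$ consecutive blocks of $2L$ elements of $I$. To each block associate the real sequence that is zero before the block, increases by $1$ at each of its first $L$ elements, decreases by $1$ at each of the last $L$, and changes at no other time. These $d+1$ sequences have disjoint supports. Let $(\alpha_j)$ be their linear combination with coefficients $c\in\R^{d+1}$, and put $u_j=(\alpha_{j-1}-\alpha_j)X(x_j)$.

Since $f_*X=X$, the sequence $\alpha_jX(x_j)$ solves the same equation as $v$ in \eqref{eq:solve}. Hence $v_j-\alpha_jX(x_j)=Df^j(x)\,z$ for a vector $z\in T_xM$ that depends linearly on $c$. As $\dim T_xM=d$, some $c\neq0$ has $z=0$. For this $c$,
$$
\frac{L^3}{3}\,|c|^2\min_{K_0}|X|^2\le\|v\|^2\le\frac{\|u\|^2}{\kappa^2}\le\frac{2L}{\kappa^2}\,|c|^2\max_{K_0}|X|^2 ,
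$$
which is false for large $L$.
\end{proof}

Let $f\in\cR$, $X\in\fz(f)$ and $(q,p)\ne(0,0)$. Let $O$ be the set of interior points of the fixed point set of $f^q\circ\varphi_p$ at which $X\neq0$. This set is open and invariant under $f$ and under the flow. Assume, by contradiction, that it is not empty. The periodic points of $f$ are hyperbolic, so $p\ne0$. Replacing $(q,p)$ by $(-q,-p)$ if necessary, we may assume that $p>0$.

By Proposition~\ref{pr:wandering}, no point of $O$ is wandering. So for every $k\ge1$ the open set of points $y\in O$ with $\operatorname{dist}(f^n(y),y)<1/k$ for some $n\ge1$ is dense in $O$. By Baire's theorem, $O$ contains a point $x$ whose forward orbit returns infinitely often to each of its neighborhoods. Let $K_0\subset O$ be a compact neighborhood of $x$. Given $\kappa>0$, let $(\zeta_j)$ be given by Lemma~\ref{le:duality}, normalized by $\sum_{j\in I}|\zeta_j|^2=1$.

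We now spread this sequence along the flow. Take a smooth function $\rho\colon\R\to[0,1]$, supported in $[-\frac34,\frac34]$ and equal to $1$ on $[-\frac14,\frac14]$, with $\sum_{k\in\Z}\rho(u-k)=1$. For a large integer $L$ define
$$
\xi(n,s)=\sum_{k=1}^L\rho\Big(\frac sp-k\Big)\,\varphi_{s-kp}\cdot\zeta_{n-kq}.
$$
On $O$ we have $\varphi_p=f^{-q}$, so $\zeta_{n-kq}$ is a covector at $f^n(\varphi_{kp}(x))$. Thus $\xi$ is a test covector. In the estimates below, $C$ does not depend on $\kappa$, $L$ or $\zeta$.

The set $K=\bigcup_{|u|\le p/4}\varphi_u(K_0)$ is a compact subset of $O$. For $|s-kp|\le p/4$ only the $k$-th term of $\xi$ is present, and so $\|\xi\|_K^2\ge L/C$. Since $f$ commutes with the flow, $\delta_0\xi$ is given by the same formula as $\xi$, with $\Delta\zeta$ in place of $\zeta$. Hence $\int|\delta_0\xi|^2\le CL\kappa^2$.

For $kp\le s\le(k+1)p$ with $1\le k<L$, the two cut-off functions involved add up to one. Therefore
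$$
\delta_1\xi(n,s)=\frac1p\,\rho'\Big(\frac sp-k\Big)\,\varphi_{s-kp}\cdot\big(\zeta_j-f^q\cdot\zeta_{j-q}\big),\qquad j=n-kq .
$$
The difference $\zeta_j-f^q\cdot\zeta_{j-q}$ is a telescoping sum of $|q|$ terms of $\Delta\zeta$, each transported by at most $|q|$ iterates of $f$. These intervals thus contribute at most $CL\kappa^2$ to $\int|\delta_1\xi|^2$. The two remaining intervals, $[0,p]$ and $[Lp,(L+1)p]$, contribute at most $C\|\zeta\|^2$. Altogether,
$$
\frac{\|\delta\xi\|^2}{\|\xi\|_K^2}\le C\Big(\kappa^2+\frac{\|\zeta\|^2}{L}\Big).
$$
Choosing first $\kappa$ and then $L$, we make this ratio as small as we wish, while $K$ stays fixed. By Proposition~\ref{pr:criterion}, $X$ is fragile. This contradicts $f\in\cR$ and proves Theorem~\ref{thm:A}. \qed

\subsection{Proof of Theorem~\ref{thm:B}}

Item (1) follows from Proposition~\ref{pr:wandering}. For item (2) we use the multiplicative ergodic theorem for $\Z^2$-actions \cite[Theorem~2.4]{BRH}, in the following form. Let $\mathcal A$ be a measurable linear cocycle over an ergodic probability preserving action of $\Z^2$, such that $\mathcal A(\mathbf n,\cdot)$ is bounded for each $\mathbf n\in\Z^2$. Then the fiber over almost every point $x$ is a direct sum of subspaces $E_\chi(x)$, indexed by finitely many linear forms $\chi\colon\Z^2\to\R$, and
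$$
\log|\mathcal A(\mathbf n,x)v|=\chi(\mathbf n)+o(|\mathbf n|)\quad\text{as }|\mathbf n|\to\infty,\qquad\text{for all }v\in E_\chi(x)\setminus\{0\}.
$$

Let $f\in\cR$ and $X\in\fz(f)$. Suppose that $X$ has no zero in a non-empty compact set $K$ that is invariant under $f$ and under the flow. The commuting maps $f$ and $\varphi_1$ preserve an ergodic probability measure on $K$. Apply the theorem to their action on $T^*M$, at a typical point $x\in K$. Since $X(x)\ne0$, there are $\chi$ and $\zeta\in E_\chi(x)$ with $\zeta(X(x))=1$. Put
$$
\xi^0(n,s)=(f^n\circ\varphi_s)\cdot\zeta .
$$
Then $\langle\xi^0,X\rangle\equiv1$, so $|\xi^0|\ge1/\max|X|$. Hence the linear form $\chi$ is non-negative, which means that $\chi=0$. It follows that $|\xi^0(n,s)|=e^{o(|n|+|s|)}$ on $\Z\times\R$.

For $0<\kappa\le1$ let
$$
\xi(n,s)=e^{-\kappa(|n|+\sqrt{1+s^2})}\,\xi^0(n,s).
$$
This is square integrable. Since $\delta_0\xi^0=\delta_1\xi^0=0$, we have $|\delta_0\xi|\le2\kappa|\xi|$ and $|\delta_1\xi|\le\kappa|\xi|$. The whole orbit of $x$ lies in $K$, so $\|\delta\xi\|<3\kappa\|\xi\|_K$. This strict inequality persists when $\xi$ is multiplied by $\rho(n/L)\rho(s/L)$, with $\rho$ as above and $L$ large, and the product is a test covector. By Proposition~\ref{pr:criterion}, $X$ is fragile, a contradiction. \qed

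\subsection{Proof of the corollaries}

Let $f\in\cR$. Suppose that $f=\varphi_1$ for a smooth flow with generator $X$. Then $X\in\fz(f)$, and $X\not\equiv0$ because $f\ne\id$. The relation $f\circ\varphi_{-1}=\id$ contradicts Theorem~\ref{thm:A}. This proves Corollary~\ref{cor:flow}.

Suppose that a compact connected Lie group acts smoothly and non-trivially, commuting with $f$. Its quotient by the kernel of the action is a non-trivial compact connected Lie group, so it contains a circle. This circle defines a non-trivial flow that commutes with $f$ and satisfies $\varphi_p=\id$ for some $p>0$, again contradicting Theorem~\ref{thm:A}. This proves Corollary~\ref{cor:compact}.

Finally, let $X\in\fz(f)$. At a periodic point $x$ of period $n$, the vector $X(x)$ is fixed by the hyperbolic linear map $Df^n(x)$, so $X(x)=0$. By Theorem~\ref{thm:B}(1), $X$ also vanishes outside $\Omega(f)$. Under the hypothesis of Corollary~\ref{cor:Lie} these points form a dense set, and so $X\equiv0$. If $(g_u)$ is a smooth path of diffeomorphisms commuting with $f$, then $(\partial_ug_u)\circ g_u^{-1}$ belongs to $\fz(f)=\{0\}$ for every $u$. Hence the path is constant. \qed

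\section{Further questions}

Suppose that $f\in\cR$ preserves a non-zero smooth field $X$. By our results, $\{X\ne0\}$ is an open set of non-wandering points that contains no periodic point. The action of $\Z\times\R$ on it is faithful, and each of its orbits accumulates on the zeros of $X$. We have not been able to exclude this configuration. The counting argument of Lemma~\ref{le:duality} is one-dimensional, and we do not know how to extend it to two-dimensional orbits.

\medskip
\noindent\emph{1. Is $\fz(f)=\{0\}$ for a $C^\infty$-generic diffeomorphism $f$ of every closed manifold?}
\medskip

The resonance in Section~\ref{sec:criterion} is reached by moving along the symmetry, so the method needs a flow. It also needs this flow to be smooth, in order to stay inside $\Diff^\infty(M)$.

\medskip
\noindent\emph{2. Can a locally residual set of smooth diffeomorphisms commute with non-trivial involutions, or have square roots?}

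\medskip
\noindent\emph{3. Does Corollary~\ref{cor:flow} remain true for flows that are only of class $C^1$?}

\end{document}
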